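\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\setlist{noitemsep}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\Rf}{\mathfrak{R}}
\newcommand{\Had}{\mathcal{R}^{\mathrm{Had}}}
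\newcommand{\Hfr}{H_{\mathrm{fr}}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}

\title{The Hadamard wavefront set of an interacting quantum field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a Hadamard state of a linear quantum field, correlation functions are singular only along null geodesics. No such statement follows from general principles once the field interacts, even in flat spacetime.

This paper proves it for the $\phi^4$ model, without perturbation theory and at arbitrary coupling, on every two-dimensional globally hyperbolic spacetime. We give a class of states in which the singular support of the two-point function is exactly the set of null-related pairs of points. Away from coincident points, and points at which light rays refocus, its wavefront set is exactly the one found by Radzikowski for free fields. The $n$-point functions obey the light-like form of the microlocal spectrum condition, which is the strongest form considered by Brunetti, Fredenhagen and K\"ohler. In particular, they are smooth at timelike separations unless two of the points lie on a common light ray.

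The main ingredient is a new estimate: the interacting time evolution preserves finiteness of all moments of the particle number, with no assumption on the energy. This makes the interaction an operator of order zero, and allows conformal Ward identities to take the place of the propagation of singularities theorem.
\end{abstract}

\section{Introduction}

A quantum field on a general curved spacetime has no vacuum, and its physical states have to be recognised by their short-distance behaviour. For linear fields the accepted criterion is the Hadamard condition. Radzikowski~\cite{Rad} showed that it is equivalent to a statement about the wavefront set of the two-point function $W$, namely
\begin{equation}\label{eq:Had}
\WF(W)=\Had:=\{(z,k;z',-k'):\ (z,k)\sim(z',k'),\ k\text{ null and future-directed}\},
\end{equation}
where $(z,k)\sim(z',k')$ means that $k$ and $k'$ are the values at $z$ and $z'$ of a parallel cotangent field along a null geodesic. Two assertions are contained in~\eqref{eq:Had}. The first is that singularities have positive frequency. The second is that they travel along light rays, so that $W$ is smooth at all other pairs of points, whether spacelike or timelike separated.

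For linear fields the second assertion follows from the first~\cite{SV,SVW}. The reason is that the antisymmetric part of $W$ does not depend on the state, and its wavefront set is supplied by the theory of linear hyperbolic equations. Fewster~\cite{Few} has recently built a general theory of Hadamard states for Green-hyperbolic operators on this observation. The same $c$-number commutator lets the two-point function control the singularities of all higher correlation functions~\cite{San,Few}. Neither mechanism is available for an interacting field.

Brunetti, Fredenhagen and K\"ohler~\cite{BFK} therefore proposed the microlocal spectrum condition as a substitute for~\eqref{eq:Had}. It describes the permitted singularities of $n$-point functions by graphs, whose edges are curves carrying future-directed causal covectors. In their definition the curves are arbitrary, so the condition is essentially one of positive frequency and says little about where singularities lie. They noted that stronger conditions result if the curves are required to be causal or light-like. They also pointed out that there is no general prediction of smoothness at timelike separation, even in Minkowski spacetime. Indeed, a generalised free field with a lacunary mass spectrum can obey the Wightman axioms and still be singular inside the light cone. Whether an interacting field has the singularities~\eqref{eq:Had} is thus a question about its dynamics.

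Interacting fields on curved spacetimes are well understood as formal power series~\cite{BF,HW1}. Beyond perturbation theory, the $P(\phi)_2$ models of Glimm and Jaffe~\cite{GJ1,GJ2} have been extended to variable coefficients~\cite{Dim,GP} and to de Sitter spacetime~\cite{FHN,BJM}. There are also Lorentzian constructions of the sine-Gordon model~\cite{BR,BFR,CFM}. We know of no nonperturbative proof, in flat or curved spacetime, that the singularities of a polynomially interacting field are confined to light rays.

The purpose of this paper is to give such a proof. Let $(M,g)$ be any two-dimensional globally hyperbolic spacetime and $P$ any real quartic polynomial with positive leading coefficient. We consider the quantum field obeying
\begin{equation}\label{eq:eom}
\Box_g\Phi+\no{P'(\Phi)}=0,
\end{equation}
with Wick ordering defined by the local geometry. We introduce a class of \emph{regular} states, which exist on every $M$ (Theorem~\ref{thm:exist}). Our main result, Theorem~\ref{thm:main}, is that in every regular state
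\begin{equation}\label{eq:main}
\WF(W_n)\subset\Gamma_n\quad(n\ge1),\qquad \Had\subset\WF(W_2).
\end{equation}
Here $\Gamma_n$ is the set described by graphs whose edges are \emph{null geodesics carrying their own cotangent vectors}. It is the same set that bounds the correlation functions of Wick polynomials of a free field. It follows that~\eqref{eq:Had} holds for the interacting two-point function, except possibly over pairs of points that lie on two different null geodesics at once. If the Cauchy surfaces are noncompact, the only such pairs are those on the diagonal. The result appears to be new even for the ground state on a flat cylinder.

The obstacle to~\eqref{eq:main} can be described physically. A field operator of high frequency $\lambda$ supplies an energy of order $\lambda$, initially carried by a few quanta. If this energy could pass into a large slowly varying field, the potential energy would become comparable to $\lambda$ and the disturbance would cease to travel at the speed of light. Energy estimates cannot exclude this. Moreover, a wavefront set bound requires the probability of such a transfer to decay faster than every power of $\lambda$. We obtain this from the estimate
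\begin{equation}\label{eq:Nintro}
\|N^jU(t,s)\xi\|\le C\|N^{j'}\xi\|,
\end{equation}
proved as Theorem~\ref{thm:number}, where $U$ is the interacting time evolution, $N$ counts particles, and $j$ is arbitrary. Rosen's higher order estimates~\cite{Ros} bound powers of $N$ by powers of a time-independent Hamiltonian. The point of~\eqref{eq:Nintro} is that the energy of $\xi$ does not appear. Given~\eqref{eq:Nintro}, any number of insertions of the interaction can be made at no cost in frequency. The conformal symmetry of the massless field is then broken only by terms of lower order, and its Ward identities yield~\eqref{eq:main}.

The proof of~\eqref{eq:Nintro} adapts several ideas from elsewhere. We use a modified energy that discounts high frequencies, as in the $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CKSTT}. Its rate of change is controlled by an operator analogue of the energy estimate of Burq and Tzvetkov~\cite{BT} for cubic wave equations with random data; these two tools were combined for a stochastic wave equation in~\cite{GKOT}. Rapid decay is obtained by iterating propagation observables, as in~\cite{HSS}. Our Ward identity is a nonperturbative relative of those in~\cite{HW2}.

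Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:number} proves~\eqref{eq:Nintro}. In Section~\ref{sec:field} we use that estimate to set up the field and its regular states, so that no earlier construction of the model needs to be assumed. The main theorem is proved in Section~\ref{sec:Had}, and Section~\ref{sec:conc} discusses its limitations. An appendix contains the proof of a geometrical lemma.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General conventions} Inner products are antilinear in the first slot. We write $X\lesssim Y$ for $X\le CY$, and $O(\lambda^{-\infty})$ for a quantity that is $O(\lambda^{-n})$ for every $n$. Our sign convention for wavefront sets is that of~\cite{Few}. Thus $(z,k)\notin\WF(W)$ if, in some local coordinates and for some test function $\chi$ with $\chi(z)\neq0$, one has $W(\chi\ee^{\ii\lambda k'\cdot z})=O(\lambda^{-\infty})$ uniformly for $k'$ near $k$. The same then holds in any coordinates, for all $\chi$ supported close enough to $z$.

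\paragraph{Spacetimes} Throughout, $(M,g)$ is connected, oriented, time-oriented, globally hyperbolic and two-dimensional. We fix a smooth spacelike Cauchy surface $\Sigma$ that is a level set of a Cauchy temporal function~\cite{BS}. The flat cylinder is $\Cc=\RR\times(\RR/2\pi\ZZ)$, with metric $\eta=\dd t^2-\dd x^2=\dd x^+\dd x^-$. Here $x^\pm=t\pm x$, and we put $\partial_\pm=\frac12(\partial_t\pm\partial_x)$. For compact $K\subset\Cc$, let
\[
\hat K=(J^-(K)\cap\{t\ge0\})\cup(J^+(K)\cap\{t\le0\}).
\]
The following is well known (compare~\cite{BGS}); a proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:frame}
$M$ can be identified with an open causally convex subset of $\Cc$ in such a way that $g=\Omega^2\eta$, $\Sigma=M\cap\{t=0\}$, and $\hat K\subset M$ for every compact $K\subset M$.
\end{lemma}

We fix such an identification. The inextendible null geodesics of $M$ are then the level sets of $x^+$ and of $x^-$ modulo $2\pi$. On a level set $\gamma$ of $x^\pm$, the covector $n_\gamma=\dd x^\pm$ is future-directed, cotangent to $\gamma$, and parallel along $\gamma$ with respect to $g$.

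\paragraph{Fock space} Let $\Ff$ be the symmetric Fock space over $\ell^2(\ZZ)$, with annihilation operators $b_k$. Put $\nu_k=\max(|k|,1)$, $H_0=\dG(\nu)$ and $N=1+\dG(1)$. The canonical fields are
\[
\phi(x)=\sum_k(4\pi\nu_k)^{-1/2}\left(b_k\ee^{\ii kx}+b_k^*\ee^{-\ii kx}\right),\qquad \pi(x)=\ii[H_0,\phi(x)],
\]
and $\phi_\kappa$ denotes the part of $\phi$ with $|k|\le\kappa$. In the Fock vacuum, $\phi$ has covariance
\begin{equation}\label{eq:cov}
C(x)=\frac1{4\pi}-\frac1{2\pi}\log|2\sin(x/2)|.
\end{equation}
The Hamiltonian of the free massless field is $\Hfr=H_0-\frac12q_0^2$, where $q_0=(b_0+b_0^*)/\sqrt2$. We use the Fr\'echet spaces
\[
\Dc=\bigcap_jD(N^j),\qquad \Dc_1=\{\xi\in\Dc\cap D(H_0):H_0\xi\in\Dc\},\qquad \Dc_\infty=\bigcap_jD(H_0^j).
\]
The last is dense in the other two. Both $\ee^{\ii tH_0}$ and $\ee^{\ii t\Hfr}$ act strongly continuously on $\Dc$.

\paragraph{Wick polynomials} Let $\Wc_d$ be the space of normal ordered polynomials of degree at most $d$ in the $b_k,b_k^*$ whose kernels are square summable. The sum of the $\ell^2$ norms of the kernels of $X$ is written $|X|$. For a polynomial $a(x;y)=\sum_{j\le4}a_j(x)y^j$, we put
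\[
V(a)=\int\no{a(x;\phi(x))}\,\dd x,
\]
and define $V_\kappa(a)$ in the same way using $\phi_\kappa$. Primes on such polynomials denote $y$-derivatives, and norms of $a$ refer to its coefficients. The $V(a)$ are multiplication operators in the representation that diagonalises $\phi$, and are self-adjoint for real $a$.

\begin{lemma}\label{lem:Wick}
Let $X\in\Wc_d$ and $X'\in\Wc_{d'}$. With constants depending only on $d$, $d'$ and $j$:
\begin{enumerate}[(a)]
\item $\|N^jXN^{-j-d/2}\|\lesssim|X|$, so $X$ acts continuously on $\Dc$;
\item $XX'\in\Wc_{d+d'}$ and $[X,X']\in\Wc_{d+d'-2}$, both with norm $\lesssim|X||X'|$;
\item $|V_\kappa(a)|\le|V(a)|\lesssim\|a\|_{L^2}$ and $|V(a)-V_\kappa(a)|\lesssim\kappa^{-1/4}\|a\|_{L^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(a) is the standard number operator estimate~\cite{GJ2}, and~(b) follows from Wick's theorem and the Cauchy--Schwarz inequality. In~(c), a kernel of degree $n$ has squared norm $\lesssim\|a_n\|_{L^2}^2\|C^n\|_{L^1}$ by Parseval's identity. For $V-V_\kappa$, one factor of $C$ may be replaced by its part with $|k|>\kappa$, which is $O(\kappa^{-1/2})$ in $L^2$.
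\end{proof}

\section{Propagation of particle number}\label{sec:number}

\subsection{Backgrounds and the main estimate}

\begin{defn}
A \emph{background} is a polynomial $c(t,x;y)=\sum_{j\le4}c_j(t,x)y^j$ with $c_j\in C^\infty(\Cc;\RR)$ and $c_4>0$. Its Hamiltonian is $H(t)=\Hfr+V(c(t))$. A \emph{solution} is a continuous function $u:\RR\to\Dc$ that obeys $\ii\partial_tu=H(t)u$ when paired with vectors of $\Dc_\infty$.
\end{defn}

For a solution, $\ee^{\ii tH_0}u(t)$ is continuously differentiable in $\Dc$, with derivative $-\ii\ee^{\ii tH_0}(H-H_0)u$. Its norm is therefore constant, and solutions are determined by their initial values.

\begin{thm}\label{thm:number}
Every background $c$ has a unitary propagator $U_c(t,s)$ on $\Ff$ such that $t\mapsto U_c(t,s)\xi$ is a solution for each $\xi\in\Dc$. For each $j$ there is $j'$ so that
\begin{equation}\label{eq:number}
\|N^jU_c(t,s)\xi\|\lesssim\|N^{j'}\xi\|
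\end{equation}
for $s,t$ in a given compact interval. The constant and $j'$ can be chosen uniformly over any set of backgrounds that is bounded in $C^\infty$ and has $c_4$ bounded away from zero over that interval.
\end{thm}

The proof occupies the rest of this section. Until Section~\ref{sec:proofnumber} we fix an integer $\kappa\ge2$ and retain only the modes $|k|\le\kappa$. The Hilbert space is then $L^2(\RR^{2\kappa+1})$, and $\Dc$ becomes Schwartz space. The operators
\[
H_\kappa(t)=H_0-\tfrac12q_0^2+V_\kappa(c(t))
\]
are Schr\"odinger operators with a common form domain, on which their forms depend smoothly on $t$. By Kisy\'nski's theorem~\cite{Kis}, a $C^2$ family of closed semibounded forms with common domain generates a unitary propagator that preserves this domain and solves the Schr\"odinger equation weakly there. We denote it by $U_\kappa$. All constants below are independent of $\kappa$ and have the uniformity stated in the theorem.

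\subsection{The soft energy}

Let $L$ be large and subject to $\log\kappa\le L^{1/20}$. Put
\[
\Lambda=L^{9/10},\qquad \epsilon=(\Lambda/L)^{1/2}=L^{-1/20},\qquad m_k=\min(\nu_k,\Lambda).
\]
The \emph{soft energy} is
\begin{equation}
A(t)=\dG(m)-\tfrac12q_0^2+V_\Lambda(c(t))+\Lambda.
\end{equation}
It is the full energy of the modes below $\Lambda$, together with a charge of only $\Lambda$ for each quantum of higher frequency. (If $\kappa\le\Lambda$, then $\phi_\Lambda$ means $\phi_\kappa$.)

Let $Y=\int\phi_\Lambda(x)^4\dd x$. The vacuum variance of $\phi_\Lambda(x)$ is $O(\log\Lambda)$, and $q_0^2\le\int\phi_\Lambda^2\,\dd x$. On undoing the Wick ordering we therefore find, for some $\gamma>0$ and all large $L$,
\begin{equation}\label{eq:Alower}
A\ge\dG(m)+\gamma Y+1\ge N,\qquad \pm\partial_tA\lesssim Y+\log^2\Lambda.
\end{equation}
The operator $A$ has discrete spectrum and Schwartz eigenfunctions. We write $E_r$ for its spectral projection onto $[0,rL]$, where $r$ ranges over bounded sets. The next lemma shows that a Wick polynomial can change $A$ only by an amount much smaller than $L$.

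\begin{lemma}\label{lem:band}
Let $X\in\Wc_d$, $X'\in\Wc_{d'}$, and let $j\ge0$ be an integer.
\begin{enumerate}[(a)]
\item $\|N^j\xi\|\lesssim\|A^j\xi\|$ for $\xi\in\Dc$.
\item $\|\ad_A^j(X)E_r\|\lesssim|X|\,L^d(\epsilon L)^j$, where $\ad_A(X)=[A,X]$.
\item $\|N^j(1-E_{r+1})XE_r\|=O(L^{-\infty})|X|$. Consequently, for unit vectors $\xi\in\Ran E_r$,
\begin{equation}\label{eq:product}
\|XX'\xi\|\le\|XE_{r+1}\|\,\|X'\xi\|+O(L^{-\infty})|X||X'|.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A=\dG(m)+\Lambda+Z$, where $Z\in\Wc_4$ is a multiplication operator with $|Z|\lesssim1$.

(a) For $j\ge1$ and $G=N^{j-1/2}$, we have
\[
\operatorname{Re}\ip{G^2\xi}{A\xi}=\ip{G\xi}{AG\xi}+\tfrac12\ip{\xi}{[G,[G,Z]]\xi}.
\]
As $Z$ changes the particle number by at most four, each commutator gains one power of $N$. By Lemma~\ref{lem:Wick}(a), the last term is $O(\|G\xi\|^2)$, and $\|G\xi\|^2\le\|N^j\xi\|\|N^{j-1}\xi\|$. Using $A\ge N$, we obtain $\|N^j\xi\|\le\|N^{j-1}A\xi\|+C\|N^{j-1}\xi\|$. The claim follows by induction.

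(b) Expand $\ad_A^j(X)$ into words containing $i$ commutators with $Z$ and $j-i$ with $\dG(m)$. As $m_k\le\Lambda$, Lemma~\ref{lem:Wick}(b) shows that such a word lies in $\Wc_{d+2i}$ and has norm $\lesssim\Lambda^{j-i}|X|$. By~(a), its operator norm on $\Ran E_r$ is $\lesssim|X|L^{d/2}\Lambda^j(L/\Lambda)^i$.

Now $X$ is a differential operator of order at most $d$. A commutator with $\dG(m)$ raises the order by at most one, while a commutator with $Z$ lowers it. The word therefore vanishes unless $i\le(j+d)/2$. As $\Lambda(L/\Lambda)^{1/2}=\epsilon L$, this proves~(b).

(c) If $A_1\ge\alpha+\delta$ and $A_2\le\alpha$ are self-adjoint, with $A_2$ bounded and $\delta>0$, the formula $R=\int_0^\infty\ee^{-sA_1}(A_1R-RA_2)\ee^{sA_2}\dd s$ gives
\begin{equation}\label{eq:Syl}
\|R\|\le\delta^{-1}\|A_1R-RA_2\|.
\end{equation}
Apply this $n$ times to $R=A^j(1-E_{r+1})XE_r$, with $\delta=L$. This gives $\|R\|\le L^{-n}\|A^j\ad_A^n(X)E_r\|$. Commuting $A^j$ to the right and using~(b), we find $\|R\|\lesssim|X|L^{d+j}\epsilon^n$ for every $n$. The first claim now follows from~(a). To obtain~\eqref{eq:product}, insert $E_{r+1}+(1-E_{r+1})$ between $X$ and $X'$.
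\end{proof}

\subsection{The rate of change of the soft energy}

Put $D=V_\kappa(c)-V_\Lambda(c)$. As $\dG(\nu-m)$ commutes with $A$, and multiplication operators commute with each other, the Heisenberg derivative of $A$ is
\begin{equation}
B:=\partial_tA+\ii[H_\kappa,A]=\partial_tA+\ii[D,\dG(m)].
\end{equation}
Thus $B\in\Wc_4$ and $|B|\lesssim\Lambda$. This would give only $\|E_rBE_r\|\lesssim\Lambda L^2$. The following improvement is the central step of the proof.

\begin{lemma}\label{lem:rate}
$\|E_rBE_r\|\lesssim L$.
\end{lemma}
\begin{proof}
Let $\xi\in\Ran E_r$ be a unit vector. By~\eqref{eq:Alower}, the expectation values of $\dG(m)$, $Y$ and $\partial_tA$ in $\xi$ are $O(L)$. We may assume $\kappa>\Lambda$, as otherwise $D=0$. The identity $[\dG(m),D]=\sum_km_k(b_k^*[b_k,D]-[D,b_k^*]b_k)$ gives
\[
|\ip{\xi}{[\dG(m),D]\xi}|\le2\ip{\xi}{\dG(m)\xi}^{1/2}\Big(\sum_km_k\|[b_k,D]\xi\|^2\Big)^{1/2},
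\]
so it is enough to show that the last sum is $O(L)$.

\emph{Separation of frequencies.} Put $\varphi=\phi_{\Lambda/4}$. For $\kappa'\in\{\Lambda,\kappa\}$, let $\rho=\phi_{\kappa'}-\varphi$. Since $\varphi$ and $\rho$ involve different modes,
\begin{equation}\label{eq:G}
\no{c'(\phi_{\kappa'})}=J+G_{\kappa'},\qquad G_{\kappa'}=v\rho+\tfrac12\no{c'''(\varphi)}\,\no{\rho^2}+\tfrac16c''''\,\no{\rho^3},
\end{equation}
where $J=\no{c'(\varphi)}$ and $v=\no{c''(\varphi)}$. With hats denoting unitary Fourier coefficients in $x$,
\[
[b_k,D]=(2\nu_k)^{-1/2}\left(\hat G_\kappa(k)-1_{|k|\le\Lambda}\hat G_\Lambda(k)+1_{|k|>\Lambda}\hat J(k)\right),\qquad |k|\le\kappa.
\]
The powers of $\varphi$ in $J$ have frequency at most $3\Lambda/4$. For $|k|>\Lambda$, therefore, $\hat J(k)$ involves only Fourier coefficients of $c$ of frequency at least $|k|/4$. These decay rapidly, and the total contribution of $J$ is $O(L^{-\infty})$. It remains to prove, for $G=G_{\kappa'}$, that
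\begin{equation}\label{eq:goal}
\sum_kw_k\|\hat G(k)\xi\|^2\lesssim L,\qquad w_k=m_k/\nu_k=\min(1,\Lambda/\nu_k).
\end{equation}

\emph{Pointwise bounds.} A linear field $X=\sum_k(\bar g_kb_k+g_kb_k^*)$ satisfies
\[
\|X\xi\|^2\lesssim\ip{\xi}{\dG(m)\xi}\sum_k|g_k|^2/m_k+\sum_k|g_k|^2.
\]
Hence $\|\rho(x)\xi\|^2\lesssim(L/\Lambda)\log\kappa$. With $\mu=L^{1/3}$, the same inequality gives $\|(\varphi-\phi_\mu)(x)\xi\|^2\lesssim L/\mu$. The Dirichlet kernel of order $\mu$ has $L^{4/3}$ norm $O(\mu^{1/4})$, so H\"older's inequality gives $\phi_\mu(x)^4\lesssim\mu Y$ and thus $\|\phi_\mu(x)\xi\|^2\lesssim(\mu L)^{1/2}$. Altogether, for every fixed $r$,
\begin{equation}\label{eq:pointwise}
\|\varphi(x)E_r\|^2\lesssim L^{2/3},\qquad \|\rho(x)E_r\|^2\lesssim L^{3/20}.
\end{equation}
By~\eqref{eq:product} these bounds may be multiplied, and they dominate the Wick ordering constants. As $w_k\le1$, Parseval's identity shows that the last two terms of $G$ contribute $O(L^{29/30})$ and $O(L^{9/20})$ to~\eqref{eq:goal}.

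\emph{The term $v\rho$.} Let $\rho^-$ and $\rho^+$ be the annihilation and creation parts of $\rho$. We have $\int\|\rho^-(x)\xi\|^2\dd x\lesssim\Lambda^{-2}\ip{\xi}{\dG(m)\xi}$, so~\eqref{eq:product} and~\eqref{eq:pointwise} give
\begin{equation}\label{eq:ann}
\int\|v(x)\rho^-(x)\xi\|^2\dd x\lesssim L^{4/3}\,L\Lambda^{-2}=L^{8/15}.
\end{equation}
The operators $\hat v(l)$ and their adjoints commute with each other and with the modes of $\rho$. The canonical commutation relations therefore give
\[
\|\widehat{v\rho^+}(k)\xi\|^2=\|\widehat{v\rho^-}(-k)\xi\|^2+\sum_{\Lambda/4<|l|\le\kappa'}\frac{\|\hat v(k+l)\xi\|^2}{4\pi\nu_l}.
\]
The sum over $k$ of the first term is controlled by~\eqref{eq:ann}. For the second, note that
\[
\sum_{|l|>\Lambda/4}\frac{w_{p-l}}{\nu_l}\le\Big(\sum_kw_k^2\Big)^{1/2}\Big(\sum_{|l|>\Lambda/4}\nu_l^{-2}\Big)^{1/2}\lesssim1
\]
uniformly in $p$. Its contribution to~\eqref{eq:goal} is therefore at most a constant times
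\begin{equation}\label{eq:quartic}
\int\|v(x)\xi\|^2\dd x\lesssim\Big\langle\xi,\int\varphi^4\,\dd x\;\xi\Big\rangle+\log^2\Lambda\lesssim\ip{\xi}{Y\xi}+\log^2\Lambda\lesssim L.
\end{equation}
Here we used M.~Riesz's theorem that Fourier partial sums are uniformly bounded on $L^4$ of the circle. This proves~\eqref{eq:goal}.
\end{proof}

\begin{lemma}\label{lem:prop}
There is $\tau>0$, independent of $L$ and $\kappa$, such that for $|t-s|\le\tau$ and every $n$,
\[
\|(1-E_6(t))U_\kappa(t,s)\xi\|\lesssim\|(1-E_1(s))\xi\|+L^{-n}\|\xi\|.
\]
\end{lemma}
\begin{proof}
Choose $K\ge1$ with $\|E_{11}BE_{11}\|\le KL$, and put $\tau=1/K$. By time reversal we may assume $t\ge s$. Let $\|\xi\|=1$ and $u=U_\kappa(t,s)\xi$, and put
\[
\tilde A=\ee^{-K(t-s)}A/L,\qquad \tilde B=\partial_t\tilde A+\ii[H_\kappa,\tilde A]=\ee^{-K(t-s)}B/L-K\tilde A.
\]
Let $E\le E_{11}$ be the spectral projection of $\tilde A$ onto $[0,4]$. Then $\|E\tilde BE\|\lesssim1$, and $\tilde B\le0$ as a form on the spectral subspace $1\le\tilde A\le4$. By Lemma~\ref{lem:band}(b),
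\begin{equation}\label{eq:adB}
\|E\ad_{\tilde A}^j(\tilde B)E\|\lesssim L^4\epsilon^j\qquad(j\ge1).
\end{equation}
The Landau--Kolmogorov inequality $\|F'\|_\infty\lesssim\|F\|_\infty^{1-1/j}\|F^{(j)}\|_\infty^{1/j}$, applied to $F(\sigma)=\ee^{\ii\sigma\tilde A}E\tilde BE\ee^{-\ii\sigma\tilde A}$ with $j$ large, now gives
\begin{equation}\label{eq:adB1}
\|E[\tilde A,\tilde B]E\|\lesssim\epsilon^{1/2}.
\end{equation}

For real nonzero $g\in C_0^\infty((1,2))$, put $f(\alpha)=\int_0^\alpha g^2$ and $F_g(t)=\ip{u}{f(\tilde A)u}$. Write $r\circ X$ for the operator with entries $r(\alpha,\alpha')X_{\alpha\alpha'}$ in an eigenbasis of $\tilde A$. Then
\begin{equation}\label{eq:DK}
F_g'(t)=\ip{u}{(f^{[1]}\circ\tilde B)u},\qquad f^{[1]}(\alpha,\alpha')=\frac{f(\alpha)-f(\alpha')}{\alpha-\alpha'}.
\end{equation}
To justify this, note that $f(\tilde A)-f(2)$ has finite rank and Schwartz range, so the weak Schr\"odinger equation may be used to differentiate $u$. The forms $A(t)$ are smooth with common domain, so their resolvents are norm differentiable. The Helffer--Sj\"ostrand formula then gives $\partial_tf(\tilde A)=f^{[1]}\circ\partial_t\tilde A$ in norm.

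The entries of $f^{[1]}\circ\tilde B$ vanish if $\alpha,\alpha'\ge2$. The blocks in which one eigenvalue is at most $2$ and the other exceeds $4$ are $O(L^{-\infty})$, by~\eqref{eq:Syl} and Lemma~\ref{lem:band}(c). So only the block $\alpha,\alpha'\le4$ matters. Choose real $\tilde g\in C_0^\infty((1,2))$ equal to $1$ near $\supp g$. For every $j$ we can write
\[
f^{[1]}(\alpha,\alpha')=g(\alpha)g(\alpha')+(\alpha-\alpha')\tilde g(\alpha)\tilde g(\alpha')r(\alpha,\alpha')+(\alpha-\alpha')^jr_j(\alpha,\alpha')
\]
with $r$ and $r_j$ smooth. Indeed, $f^{[1]}-g\otimes g$ vanishes on the diagonal, and its product with $1-\tilde g\otimes\tilde g$ vanishes near the diagonal. Expansion in a Fourier series shows that $\|r\circ EXE\|\lesssim\|EXE\|$ for any smooth $r$.

The first term contributes $g(\tilde A)\tilde Bg(\tilde A)\le0$ to $f^{[1]}\circ\tilde B$. Using~\eqref{eq:adB1} and~\eqref{eq:adB} for the other two, we obtain
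\[
F_g'\le C\epsilon^{1/2}\|\tilde g(\tilde A)u\|^2+O(L^{-\infty})\le C\epsilon^{1/2}F_{g_1}+O(L^{-\infty}),
\]
where $g_1\in C_0^\infty((1,2))$ is nonzero and supported to the left of $\supp\tilde g$. Hence
\[
\sup_tF_g\lesssim\|(1-E_1(s))\xi\|^2+\epsilon^{1/2}\sup_tF_{g_1}+O(L^{-\infty}).
\]
Iterating, the middle term can be replaced by any power of $\epsilon$. Finally, $1-E_6(t)\lesssim f(\tilde A)$ because $6>2\ee$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:number}}\label{sec:proofnumber}

By Lemma~\ref{lem:Wick}, $\|A^j\xi\|\lesssim\Lambda^j\|N^{2j}\xi\|$. Taking $j=10n$ gives $\|(1-E_1)\xi\|\lesssim L^{-n}\|N^{20n}\xi\|$. Lemma~\ref{lem:band}(a) gives $\|1_{N>L^2}E_6\|\lesssim L^{-n}$. Together with Lemma~\ref{lem:prop}, these imply
\[
\|1_{N>L^2}U_\kappa(t,s)\xi\|\lesssim L^{-n}\|N^{20n}\xi\|
\]
for $|t-s|\le\tau$ and all large $L\ge(\log\kappa)^{20}$. Sum over dyadic $L$ with $n=2j+1$, and then compose finitely many time steps. The result is
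\begin{equation}\label{eq:polylog}
\|N^jU_\kappa(t,s)\xi\|\lesssim(\log\kappa)^{C_j}\|N^{j'}\xi\|
\end{equation}
on any compact time interval.

Now restore the modes $|k|>\kappa$ and let them evolve freely. Their number is conserved, so~\eqref{eq:polylog} holds on $\Ff$ after increasing $j'$. In particular $U_\kappa(t,s)\xi$ is continuous in $\Dc$ for $\xi\in\Dc$, by interpolation. Duhamel's formula reads
\[
(U_{2\kappa}-U_\kappa)(t,s)\xi=-\ii\int_s^tU_{2\kappa}(t,r)\,(V_{2\kappa}-V_\kappa)(c(r))\,U_\kappa(r,s)\xi\,\dd r.
\]
By~\eqref{eq:polylog} and Lemma~\ref{lem:Wick}, each seminorm of the right-hand side is $\lesssim\kappa^{-1/5}\|N^{j''}\xi\|$ for some $j''$. So $U_{2^n}(t,s)\xi$ converges in $\Dc$, locally uniformly in $s$ and $t$. The limit is a solution and obeys~\eqref{eq:number}. It is isometric and has the composition law of a propagator, so it extends to a unitary propagator on $\Ff$. \qed

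\section{The interacting field}\label{sec:field}

\subsection{Fields and regular vectors}

A \emph{test polynomial} is a polynomial $h=\sum_{j\le4}h_jy^j$ with $h_j\in C_0^\infty(\Cc)$. For a background $c$, define operators on $\Dc$ by
\[
\Phi_c(t,a)=U_c(0,t)V(a)U_c(t,0),\qquad \Phi_c(h)=\int\Phi_c(t,h(t))\,\dd t.
\]
More generally, let $T(h_1,\dots,h_n)$ be the integral over $t_1,\dots,t_n$ of the product of the $\Phi_c(t_i,h_i(t_i))$, with later times to the left. Thus $T(h)=\Phi_c(h)$. For supports in a fixed compact set, Theorem~\ref{thm:number} and Lemma~\ref{lem:Wick} give
\begin{equation}\label{eq:order0}
\|N^jT(h_1,\dots,h_n)\xi\|\lesssim\|N^{j'}\xi\|\prod_i\|h_i\|_\infty.
\end{equation}
No derivatives of the $h_i$ occur in~\eqref{eq:order0}. This is the sense in which the interaction has order zero.

For two backgrounds, we have on $\Dc$
\begin{equation}\label{eq:Duh}
U_{\tilde c}(t,s)-U_c(t,s)=-\ii\int_s^tU_{\tilde c}(t,r)V(\tilde c(r)-c(r))U_c(r,s)\,\dd r.
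\end{equation}
By iteration and~\eqref{eq:number}, $U_c(t,s)\xi\in\Dc$ depends smoothly on any finite set of parameters on which $c$ and $\xi$ depend smoothly, locally uniformly in $s$ and $t$.

\begin{defn}
A vector $\xi\in\Dc$ is \emph{regular} for $c$ if $t\mapsto U_c(t,0)\xi$ belongs to $C^\infty(\RR;\Dc)$. The space of these vectors is denoted $\Sc_c$.
\end{defn}

\begin{lemma}\label{lem:regular}
Let $c$ be a background.
\begin{enumerate}[(a)]
\item If $F\in C_0^\infty(\RR;\Dc)$ then $\int U_c(0,t)F(t)\dd t\in\Sc_c$. In particular, $\Sc_c$ is dense.
\item A solution that is smooth on one open interval is smooth everywhere. So $\Sc_c$ depends only on $c$ near $t=0$.
\item Smooth solutions belong to $C^\infty(\RR;\Dc_1)$.
\item Each $T(h_1,\dots,h_n)$ maps $\Sc_c$ to itself.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $(G^+F)(t)=\int_{-\infty}^tU_c(t,s)F(s)\dd s$, and define $G^-F$ by integrating from $t$ to $\infty$. Then $(G^\pm F)(t+\sigma)$ equals the same expression at time $t$, with $c$ and $F$ translated by $\sigma$. Smooth dependence on parameters shows that $G^\pm F\in C^\infty(\RR;\Dc)$.

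Part~(a) follows by considering $G^+F+G^-F$, and density by letting $F$ approximate $\delta(t)\xi$. For~(b), apply~(a) to $F=\theta u$, where $\theta$ is supported in the given interval and has unit integral. Part~(c) follows from $H_0u=\ii\partial_tu-(H-H_0)u$. For~(d), let $u=U_c(\cdot,0)\xi$. Then $T(h_1,\dots,h_n)\xi$ is a sum over orderings of vectors as in~(a), with $F=V(h_1)G^+V(h_2)\cdots G^+V(h_n)u$.
\end{proof}

\subsection{Locality and the field equation}

For a finite union $I$ of open arcs, let $\Rf(I)$ be the von Neumann algebra generated by the Weyl operators of $\phi$ and $\pi$ with test functions supported in $I$. Algebras of disjoint sets commute. The first part of the next lemma is the finite propagation speed argument of Segal and of Glimm and Jaffe~\cite{Seg,GJ1}.

\begin{lemma}\label{lem:local}
Let $c$ be a background.
\begin{enumerate}[(a)]
\item If $a$ is real and $I$ contains the closed $|t|$-neighbourhood of $\supp a$, then $\Phi_c(t,a)$ extends to a self-adjoint operator affiliated with $\Rf(I)$.
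\item Fields with causally disjoint supports commute on $\Dc$.
\item $\Phi_c(h)$ depends only on $c$ near $\hat K$, where $K=\supp h$.
\item $\Phi_c((\Box_\eta f)y+fc')=0$ for $f\in C_0^\infty(\Cc)$. The Cauchy data of the field at $t=0$ are $(\phi,\pi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Conjugation by $\ee^{\ii t\Hfr}$ enlarges localisation regions by at most $|t|$. Conjugation by $\ee^{\ii sV(c(t))}$ preserves each $\Rf(I)$, because the parts of the integral over $I$ and over its complement are affiliated with $\Rf(I)$ and its commutant respectively. It therefore suffices to show that $U_c$ is a strong limit of Trotter products.

Let $u_I$ and $V_I$ be a solution and the interaction, both in the interaction picture of $\Hfr$. Then $u_I$ is $C^1$ in $\Dc$ with derivative $-\ii V_Iu_I$. Hence $\|u_I(t+\delta)-\ee^{-\ii\delta V_I(t)}u_I(t)\|=o(\delta)$, locally uniformly in $t$. Summing these errors, using unitarity, proves convergence.

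(b) Apply~(a) with the origin of time moved to the time of one of the two fields. Their unitary groups then commute, and we may differentiate on $\Dc$.

(c) Interpolate linearly between two backgrounds $c,\tilde c$ that agree near $\hat K$. By~\eqref{eq:Duh}, the derivative of $\Phi(t,h(t))$ along the interpolation is $\ii\int_0^t[\Phi(s,\tilde c(s)-c(s)),\Phi(t,h(t))]\dd s$. This vanishes by~(b).

(d) For $a\in C^\infty(\RR/2\pi\ZZ)$, differentiate $\Phi_c(t,ay)$ twice in the interaction picture, using $[V(c),\phi(a)]=0$ and $\ii[V(c),\pi(a)]=-V(ac')$.
\end{proof}

\subsection{Regular states on a curved spacetime}

Wick powers on $M$ are defined by subtracting the Hadamard singularity $-(4\pi)^{-1}\log(|\sigma|/\ell^2)$, where $\sigma$ is the squared geodesic distance and $\ell$ is a fixed length. By~\eqref{eq:cov}, the covariance $C$ exceeds this expression by $w=(4\pi)^{-1}(1+\log(\Omega^2/\ell^2))$ in the coincidence limit. Taking the volume element into account, a geometrically ordered polynomial $h$ on $M$ thus corresponds to the Fock ordered polynomial
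\[
h_\Omega=\Omega^2\exp(\tfrac12w\,\partial_y^2)h.
\]

Say that a background is \emph{adapted} to a compact $K\subset M$ if it equals $P_\Omega$ near $\hat K$. Such backgrounds exist by Lemma~\ref{lem:frame}. For a test polynomial $h$ supported in $M$, put $\Phi_M(h)=\Phi_c(h_\Omega)$, with $c$ adapted to $\supp h$. This is independent of $c$ by Lemma~\ref{lem:local}(c). We write $\no{\Phi^j}(f)=\Phi_M(fy^j)$ and $\Phi=\no{\Phi^1}$. By Lemma~\ref{lem:local}, these fields commute at spacelike separation, and $\Phi$ has canonical Cauchy data and obeys~\eqref{eq:eom}.

Let $\Ac(M)$ be the unital $*$-algebra of operators on $\Dc$ generated by the $\Phi_M(h)$, and let $\Ac(M;K)$ be generated by those with $\supp h\subset K$.

\begin{defn}
A state $\omega$ on $\Ac(M)$ is \emph{regular} if, for every compact $K\subset M$, there are a background $c$ adapted to $K$ and a unit vector $\psi\in\Sc_c$ such that $\omega(X)=\ip{\psi}{X\psi}$ for all $X\in\Ac(M;K)$.
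\end{defn}

\begin{thm}\label{thm:exist}
Regular states exist for every $M$. If $\omega$ is regular and $\omega(X^*X)=1$, then $\omega(X^*\,\cdot\,X)$ is regular. If $\Sigma$ is compact, there is a dense $\Ac(M)$-invariant subspace of $\Ff$ whose unit vectors all define regular states.
\end{thm}
\begin{proof}
The second statement follows from Lemma~\ref{lem:regular}(d). For the third, take the space $\Sc_c$ for any $c$ that equals $P_\Omega$ near $\Sigma$, and use Lemma~\ref{lem:regular}(a,b,d).

For general $M$ we use a deformation argument. Choose $\chi_n\in C_0^\infty(M;[0,1])$, equal to $1$ on any given compact set for large $n$. Choose also $\theta\in C^\infty(M;[0,1])$, equal to $1$ near $\Sigma$ and vanishing to the past of some Cauchy surface. Regarding $P$ as a constant background, put
\[
c_n=P+\chi_n(P_\Omega-P),\qquad d_n=P+\theta\chi_n(P_\Omega-P).
\]
Fix a unit vector $\xi\in\Sc_P$ and set $\psi_n=U_{d_n}(0,-T)U_P(-T,0)\xi$, which is independent of $T$ for large $T$. By Lemma~\ref{lem:regular}(b), $\psi_n\in\Sc_{d_n}=\Sc_{c_n}$.

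Let $K\subset M$ be compact and $X\in\Ac(M;K)$. For large $n$, the background $c_n$ is adapted to $K$. The set $J^-(\hat K\cap\Sigma)\cap\supp\theta$ is compact, so $d_{n'}-d_n$ vanishes near $J^-(\hat K\cap\Sigma)$ for large $n,n'$. Along the linear interpolation between $d_n$ and $d_{n'}$, the corresponding vector $\psi$ has derivative $-\ii Z\psi$, where
\[
Z=\int_{-\infty}^0\Phi(s,d_{n'}(s)-d_n(s))\,\dd s.
\]
This operator is symmetric. By Lemma~\ref{lem:local}(a), the fields in $Z$ and those in $X$ are localised in disjoint subsets of $\{t=0\}$, so $Z$ commutes with $X$. Hence $\ip{\psi_n}{X\psi_n}$ is constant for $n$ beyond a value depending only on $K$. The limit is a regular state.
\end{proof}

\begin{rem}
On the flat cylinder, $H$ is the usual $\phi^4_2$ Hamiltonian in a periodic box. Rosen's estimates~\cite{Ros} state that $N^j(H+C)^{-j}$ is bounded for all $j$. Every eigenvector of $H$ therefore lies in $\Dc$ and is regular. In particular, the results of the next section apply to the ground state.
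\end{rem}

\section{The Hadamard condition}\label{sec:Had}

\subsection{The main theorem}

Given $z_1,\dots,z_n\in M$, an \emph{edge} consists of indices $i<j$, a null geodesic $\gamma$ through $z_i$ and $z_j$, and a number $\alpha\ge0$. It contributes the covector $\alpha n_\gamma$ at $z_i$ and $-\alpha n_\gamma$ at $z_j$. Let $\Gamma_n$ be the set of nonzero $(z_1,k_1;\dots;z_n,k_n)\in T^*M^n$ for which there is a finite collection of edges whose contributions at each index $i$ sum to $k_i$.

\begin{thm}\label{thm:main}
Let $M$ be a two-dimensional globally hyperbolic spacetime, $P$ a real quartic polynomial with positive leading coefficient, and $\omega$ a regular state on $\Ac(M)$.
\begin{enumerate}[(a)]
\item For $j_1,\dots,j_n\le4$, the correlation function $W_n=\omega(\no{\Phi^{j_1}}\cdots\no{\Phi^{j_n}})$ is a distribution with $\WF(W_n)\subset\Gamma_n$. In particular, $W_n$ is smooth wherever no two of its arguments lie on a common null geodesic.
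\item The two-point function $W$ of $\Phi$ obeys $\Had\subset\WF(W)\subset\Gamma_2$. Its singular support is exactly the set of pairs lying on a common null geodesic. Over all pairs that do not lie on two distinct null geodesics,
\[
\WF(W)=\Had.
\]
\end{enumerate}
\end{thm}

The excluded pairs are those on the diagonal and, for compact $\Sigma$, those at which the two light rays from a point meet again. There $\Gamma_2$ also contains timelike covectors, as does the wavefront set of the square of a free two-point function. In all cases $\Gamma_2\subset\mathcal V^+\times(-\mathcal V^+)$, where $\mathcal V^+$ is the cone of nonzero future-directed causal covectors. So $W$ also satisfies the wavefront set condition that defines $\mathcal V^+$-Hadamard states in~\cite{Few}.

The theorem is local, so it suffices to work on $\Cc$ with a background $c$ and a vector in $\Sc_c$. We treat the coordinate $x^+$; the reflection $x\mapsto-x$ gives the corresponding results for $x^-$.

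\subsection{Chiral charges}

Fix a smooth, strictly positive, $2\pi$-periodic function $f$. Regard it as the function $f(x^+)$ on $\Cc$, and let $X=f\partial_+$. This conformal Killing field acts on polynomials by
\begin{equation}\label{eq:delta}
\delta a=\partial_+(fa)+\frac{\partial_+f}{8\pi}\,a''.
\end{equation}
Let $\jmath=\frac12(\pi+\partial_x\phi)$, and define
\[
L_f(t)=\int f(t+x)\,\no{\jmath(x)^2}\,\dd x,\qquad Q_c(t)=L_f(t)+\tfrac12V(fc(t)).
\]
The annihilation part $\jmath^-$ of $\jmath$ contains only modes with $k\le0$. The terms $\jmath^-\jmath^-$ and $\jmath^+\jmath^+$ in $L_f$ therefore have rapidly decaying kernels and lie in $\Wc_2$. The remaining term, $2\int f\jmath^+\jmath^-\dd x$, is nonnegative. It equals $\dG(l)$ for a one-particle operator $l$ with $l\nu^{-1}$ bounded. Thus $Q_c(t)$ is a smooth family of symmetric operators from $\Dc_1$ to $\Dc$, and
\begin{equation}\label{eq:Qlower}
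\ip{\xi}{Q_c(t)\xi}\ge-C\|\xi\|\,\|N^2\xi\|,\qquad \xi\in\Dc_1,
\end{equation}
locally uniformly in $t$. The charge $Q_c$ is conserved up to a term of order zero.

\begin{lemma}\label{lem:conserve}
For every smooth solution $u$,
\[
Q_c(t)u(t)=U_c(t,s)Q_c(s)u(s)+\int_s^tU_c(t,r)V(\delta c(r))u(r)\,\dd r.
\]
\end{lemma}
\begin{proof}
Commutators of symmetric operators $R,R'$ are understood here as the forms $\ip{R\xi'}{R'\xi}-\ip{R'\xi'}{R\xi}$ on $\Dc_1\times\Dc_1$. We claim that
\begin{align}
\ii[\Hfr,L_f]&=-\partial_tL_f,\label{eq:com1}\\
\ii[L_f,V(a)]&=\tfrac{\ii}{2}[\Hfr,V(fa)]-V\Big(\tfrac12\partial_x(fa)+\frac{\partial_xf}{8\pi}a''\Big)\label{eq:com2}
\end{align}
for smooth $a$. By continuity it is enough to check these on $\Dc_\infty$, where normal ordered products at a point are well-defined forms. The first follows from $\ii[\Hfr,\jmath]=\partial_x\jmath$.

For the second, let $\Pi_\kappa$ be the Fourier projection onto $|k|\le\kappa$. As $\ii[L_f,\phi]=f\jmath$, Wick's theorem gives
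\[
\ii[L_f,V_\kappa(a)]=\int\no{a'(\phi_\kappa)\,\Pi_\kappa(f\jmath)}\,\dd x+\tfrac12V_\kappa(\beta_\kappa a'').
\]
Here $\beta_\kappa$ is twice the real part of the vacuum expectation of $\phi_\kappa\,\Pi_\kappa(f\jmath)$. It is the restriction to the diagonal of $(\Pi_\kappa\otimes\Pi_\kappa)\beta$, where
\[
\beta(x,x')=\tfrac12\left(f(t+x)-f(t+x')\right)(\partial_xC)(x-x').
\]
By~\eqref{eq:cov}, $\beta$ is smooth and $\beta(x,x)=-\partial_xf/4\pi$. Letting $\kappa\to\infty$, we get
\[
\ii[L_f,V(a)]=\int f\,\no{a'(\phi)\jmath}\,\dd x-\frac1{8\pi}V((\partial_xf)a'').
\]
The same calculation gives $\ii[\Hfr,V(fa)]=\int f\no{a'(\phi)\pi}\dd x$. Integration by parts gives $\int f\no{a'(\phi)\partial_x\phi}\dd x=-V(\partial_x(fa))$. This proves~\eqref{eq:com2}.

The operators $V(a)$ commute with each other, so~\eqref{eq:com1} and~\eqref{eq:com2} imply $\partial_tQ_c+\ii[H,Q_c]=V(\delta c)$. If $\tilde u$ is another smooth solution, Lemma~\ref{lem:regular}(c) allows us to conclude that $\partial_t\ip{\tilde u}{Q_cu}=\ip{\tilde u}{V(\delta c)u}$. Now integrate, and use the density of the values $\tilde u(t)$.
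\end{proof}

\subsection{The Ward identity}

Given $T_0>0$, choose $\zeta\in C_0^\infty(\RR)$ that equals $1$ on $[-T_0,T_0]$ and is monotone on each half-line. On $\Sc_c$, define
\[
\Qc(t)=U_c(0,t)Q_c(t)U_c(t,0),\qquad \Qc=\int_{-\infty}^0\zeta'(t)\Qc(t)\,\dd t.
\]
By Lemma~\ref{lem:regular}(a,c), $\Qc$ is a symmetric operator that maps $\Sc_c$ to itself. As $\zeta'\ge0$ on the negative half-line,~\eqref{eq:Qlower} and~\eqref{eq:number} give
\begin{equation}\label{eq:Qclower}
\ip{\xi}{\Qc\xi}\ge-C\|\xi\|\,\|N^j\xi\|,\qquad\xi\in\Sc_c,
\end{equation}
for some $j$. Let $e$ be the test polynomial $\zeta\,\delta c$.

\begin{lemma}\label{lem:Ward}
For test polynomials supported in $|t|<T_0$, one has on $\Sc_c$
\begin{equation}\label{eq:Ward}
[\Qc,T(h_1,\dots,h_n)]=\ii\sum_iT(h_1,\dots,\delta h_i,\dots,h_n)+T(h_1,\dots,h_n,e)-T(e)T(h_1,\dots,h_n).
\end{equation}
\end{lemma}
\begin{proof}
For a small real test polynomial $h$ and large $T$, put
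\[
S(h)=U_c(0,T)U_{c+h}(T,-T)U_c(-T,0).
\]
This is independent of $T$, and preserves $\Sc_c$ by Lemma~\ref{lem:regular}(b). By~\eqref{eq:Duh},
\begin{equation}\label{eq:gen}
T(h_1,\dots,h_n)=\ii^n\partial_{s_1}\cdots\partial_{s_n}S(s_1h_1+\dots+s_nh_n)|_{s=0}.
\end{equation}

Suppose that $h$ is supported in $|t|<T_0$, and let $\pm T_\pm\ge T_0$. Then $Q_{c+h}(T_\pm)=Q_c(T_\pm)$. Lemma~\ref{lem:conserve} for the background $c+h$ gives
\[
\Qc(T_+)S(h)-S(h)\Qc(T_-)=\int_{T_-}^{T_+}U_c(0,T)U_{c+h}(T,r)V((\delta c+\delta h)(r))U_{c+h}(r,-T)U_c(-T,0)\,\dd r.
\]
Average over $T_\pm$ with the probability densities $\mp\zeta'(T_\pm)$. The indicator function of $[T_-,T_+]$ averages to $\zeta$. Writing $\Qc^+$ for the average of $\Qc(T_+)$, we obtain
\[
\Qc^+S(h)-S(h)\Qc=\ii\,\partial_sS(h+s(\delta h+e))|_{s=0}.
\]
The case $h=0$ gives $\Qc^+=\Qc+T(e)$. Now take matrix elements between vectors of $\Sc_c$, let $\Qc^+$ act to the left, and differentiate as in~\eqref{eq:gen}. By Lemma~\ref{lem:regular}(a,d) this gives~\eqref{eq:Ward} for real $h_i$. The general case follows by multilinearity.
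\end{proof}

Near any point of $\Cc$, use the coordinates $z=(\int\dd x^+/f,\;x^-)$, in which $X$ is a coordinate vector field. The derivative of a linear phase $k\cdot z$ along $X$ is then the constant $k(X)$.

\begin{lemma}\label{lem:decay}
Let $\psi\in\Sc_c$, let $a_1,\dots,a_n$ be test polynomials supported in such charts, and put $h_i=\ee^{\ii\lambda k_i\cdot z}a_i$. Then
\[
\Phi_c(h_1)\cdots\Phi_c(h_n)\psi=O(\lambda^{-\infty})\quad\text{in }\Dc,
\]
uniformly on compact sets of $(k_1,\dots,k_n)$ on which $\sigma:=\sum_ik_i(X)>0$.
\end{lemma}
\begin{proof}
Consider the class of all families $v=T(\cdots)\cdots T(\cdots)\xi$ of the following kind. The vector $\xi\in\Sc_c$ is fixed. For each $i$, exactly one argument is $\ee^{\ii\lambda k_i\cdot z}$ times a fixed test polynomial supported in the $i$th chart. All other arguments are fixed test polynomials. Each such $v$ takes values in $\Sc_c$, and is bounded in $\Dc$ by~\eqref{eq:order0}.

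Given $v$, choose $T_0$ so large that all its arguments are supported in $|t|<T_0$. Commute $\Qc$ through to $\xi$ using~\eqref{eq:Ward}. We have $\Qc\xi\in\Sc_c$ and
\[
\delta(\ee^{\ii\lambda k\cdot z}a)=\ee^{\ii\lambda k\cdot z}\left(\ii\lambda k(X)a+\delta a\right).
\]
It follows that $(\Qc+\lambda\sigma)v=\sum_lv_l$ is a finite sum of members of the same class. Taking the inner product with $v$ and using~\eqref{eq:Qclower}, we find
\begin{equation}\label{eq:gain}
\lambda\sigma\|v\|\le C\|N^jv\|+\sum_l\|v_l\|.
\end{equation}

Suppose that every member of the class is $O(\lambda^{-\alpha})$ in norm, as is true for $\alpha=0$. The inequality $\|N^jv\|\le\|v\|^{1-s}\|N^{j/s}v\|^s$, with $s>0$ small, shows that every member is then $O(\lambda^{-\alpha+1/2})$ in $\Dc$. By~\eqref{eq:gain}, every member is $O(\lambda^{-\alpha-1/2})$ in norm. The lemma follows by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

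(a) By~\eqref{eq:order0} and the kernel theorem, $W_n$ is a distribution. Take $h_i$ as in Lemma~\ref{lem:decay}. For $0\le j\le n$,
\[
\ip{\psi}{\Phi_c(h_1)\cdots\Phi_c(h_n)\psi}=\ip{\Phi_c(\bar h_j)\cdots\Phi_c(\bar h_1)\psi}{\Phi_c(h_{j+1})\cdots\Phi_c(h_n)\psi}.
\]
Both vectors on the right are bounded. By Lemma~\ref{lem:decay}, the first decays rapidly if $\sum_{i\le j}k_i(X)<0$, and the second does so if $\sum_{i>j}k_i(X)>0$. Every point $(z_1,k_1;\dots;z_n,k_n)$ of $\WF(W_n)$ therefore satisfies
\[
\sum_{i\le j}f(x_i^+)\,k_i(\partial_+)\ge0\quad(1\le j\le n),\qquad \sum_{i\le n}f(x_i^+)\,k_i(\partial_+)=0.
\]
This holds for all $f>0$, and so by continuity for all $f\ge0$.

Let $\gamma$ be a level set of $x^+$ that contains some of the points, with indices $i_1<\dots<i_p$. Choose $f$ to equal $1$ on $\gamma$ and to vanish at all the other points. Then the partial sums $\alpha_r=\sum_{s\le r}k_{i_s}(\partial_+)$ are nonnegative, and $\alpha_p=0$. For $r<p$, join $i_r$ to $i_{r+1}$ by an edge along $\gamma$ with weight $\alpha_r$. These edges contribute exactly $k_i(\partial_+)\dd x^+$ at each $z_i\in\gamma$. Repeat this for every such $\gamma$, and for $x^-$. As $k_i=k_i(\partial_+)\dd x^++k_i(\partial_-)\dd x^-$, the point lies in $\Gamma_n$.

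(b) The upper bound is the case $n=2$ of~(a). Over pairs lying on at most one common null geodesic, $\Gamma_2$ coincides with $\Had$. So it remains only to prove $\Had\subset\WF(W)$.

Let $z_1,z_2$ lie on one level set of $x^+$. Take arbitrary test functions $f_i\ge0$ with $f_i(z_i)>0$, and put $g_i=\ee^{-\ii\lambda x^+}f_i$ for positive integers $\lambda$. Let $\phi_{\mathrm{fr}}$ be the free massless field with Cauchy data $(\phi,\pi)$. By Lemma~\ref{lem:local}(d) and d'Alembert's formula,
\[
\Phi_c(g_iy)=\phi_{\mathrm{fr}}(g_i)-\Phi_c(g_i^\sharp c').
\]
Here, for $\pm t(z)>0$, the value $g_i^\sharp(z)$ is half the integral of $g_i$ over $J^\pm(z)$, computed on the universal cover. An integration by parts in $x^+$ gives $\|g_i^\sharp\|_\infty=O(\lambda^{-1})$. The bound~\eqref{eq:order0} does not require smooth coefficients, so $\Phi_c(g_i^\sharp c')\psi=O(\lambda^{-1})$.

The mode expansion of the free field gives $\phi_{\mathrm{fr}}(g_i)\psi=b^*(u_i)\psi+O(\lambda^{-\infty})$. The vector $u_i\in\ell^2(\ZZ)$ is supported on the negative integers, with
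\[
u_i(-n)=(4\pi n)^{-1/2}\int_0^{2\pi}F_i(s)\ee^{\ii(n-\lambda)s}\dd s,
\]
where $F_i(s)\dd s$ is the push-forward of $f_i\,\dd t\,\dd x$ under $x^+$ modulo $2\pi$. By Parseval's identity,
\[
\lambda\ip{u_1}{u_2}\longrightarrow\tfrac12\int_0^{2\pi}F_1F_2\,\dd s>0.
\]
Moreover, $\lambda^{1/2}u_i$ tends weakly to zero, so $\|b(u_i)\psi\|=o(\lambda^{-1/2})$. It follows that
\[
\ip{\psi}{\Phi_c(\bar g_1y)\Phi_c(g_2y)\psi}=\ip{u_1}{u_2}+o(\lambda^{-1}),
\]
which does not decay rapidly. The supports of the $f_i$ may be arbitrarily small, so $(z_1,\dd x^+;z_2,-\dd x^+)\in\WF(W)$. The argument for $x^-$ is the same. \qed

\section{Conclusion}\label{sec:conc}

We have shown that the singularities of the $\phi^4_2$ field travel along light rays, on every two-dimensional globally hyperbolic spacetime and at every coupling. The geometrical content of Radzikowski's condition thus survives in a theory with no linear field equation and no $c$-number commutator. Their place is taken by the particle number estimate of Theorem~\ref{thm:number}.

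Several questions remain. First, our proof of that estimate is specific to quartic interactions. Most importantly, \eqref{eq:quartic} uses the fact that $(P'')^2$ grows no faster than $P$. The arguments of Sections~\ref{sec:field} and~\ref{sec:Had} do not depend on the degree, so an extension of Theorem~\ref{thm:number} would settle the matter for all $P(\phi)_2$ models. Second, although regular states exist on Minkowski spacetime, we have not shown that the infinite volume vacuum is one of them. That would require local particle number estimates, uniform in the volume. Third, we have worked with one choice of Cauchy surface and conformal coordinates. Theorem~\ref{thm:main} holds for each choice, but we have not compared the resulting classes of regular states. An intrinsic description of these states by a wavefront set condition would complete the analogy with the linear theory of~\cite{Few}.

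\appendix
\section{Proof of Lemma~\ref{lem:frame}}\label{app}

Pass to the universal cover of $M$ and choose an oriented coordinate $s$ on the lift of $\Sigma$. If $\Sigma$ is compact, let the deck group act on $s$ by translations through multiples of $2\pi$. Otherwise, let $s$ range over $(0,1)$. There are two smooth null foliations, each of whose leaves meets the lift of $\Sigma$ exactly once and transversally. Define $x^+(z)$ and $-x^-(z)$ to be the values of $s$ at which the left-moving and right-moving leaves through $z$ do so. These functions have independent future-directed null differentials, so $g=\Omega^2\dd x^+\dd x^-$.

Each level set of one function is a single leaf, along which the other is strictly monotone. Hence $(x^+,x^-)$ is an embedding into $\RR^2$. Its image $U$ meets each null line in an interval, which crosses $t=0$ if it is nonempty, and $U\cap\{t=0\}$ is the lift of $\Sigma$.

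For $z\in U$, the two null segments from $z$ to $t=0$ lie in $U$, as does the segment of $t=0$ between them. The triangle they bound is a union of null segments with endpoints on its boundary, so it also lies in $U$. Thus $\hat K\subset U$ for compact $K\subset U$. Any point causally between two points of $U$ lies in the triangle of one of them, so $U$ is causally convex. If $\Sigma$ is compact, the construction descends to the cylinder. Otherwise $U$ lies in a diamond with base of length $1$, which embeds in $\Cc$ as a causally convex subset. \qed

\end{document}
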